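\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}

\title{From geodesic rays to test configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\section{Introduction}
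This paper is concerned with the way back from geodesic rays in the space of K\"ahler metrics to test configurations. Let $(M,L)$ be a polarized manifold of complex dimension $n$. After the work of Arezzo-Tian~\cite{AT}, Phong-Sturm~\cite{PS1} and Chen-Tang~\cite{CT}, one knows that a test configuration induces a geodesic ray from every K\"ahler metric in $c_1(L)$. Chen and Tang left the converse open. Their Question A asks for natural geometric conditions on a ray, and for a canonical construction, which produce a test configuration with the same degeneration as the ray. We answer that question here.

Much has since been learned about approximation. Ross-Witt Nystr\"om~\cite{RWN} and Berman-Boucksom-Jonsson~\cite{BBJ} related rays to filtrations and to non-Archimedean potentials. C.~Li~\cite{Li} proved that a ray with finite $\yen$ invariant (the slope at infinity of the K-energy) is a limit of rays of test configurations. These results do not decide when a ray comes from one test configuration, which is a problem of finite generation. The difference is essential. Uniform and completed forms of the Yau-Tian-Donaldson conjecture are now theorems~\cite{BJ,DZ,Tru}, while Liu~\cite{Liu} has found a K-polystable manifold with no constant scalar curvature K\"ahler (cscK) metric.

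An irrational holomorphic vector field on $\PP^2$ generates a ray along which the geometry does not change at all. So one must allow test configurations with real weights, or $\R$-test configurations. A small change of the weights turns one of these into an ordinary test configuration with the same central fiber. We say that a ray $\rho$ is \emph{shadowed} by K\"ahler metrics $\omega_j\in c_1(L)$ if, for some times $t_j\to\infty$, the $d_1$ distance from $\rho(t_j)$ to a potential of $\omega_j$ is $o(t_j)$. (Precise definitions are in Section 2.) In Section 4, we prove

\begin{thm}\label{main}
Let $\rho$ be a geodesic ray of finite energy.
\begin{enumerate}
\item If $\rho$ is shadowed by metrics $\omega_j$ with bounded diameter and Ricci curvature bounded below, then it is induced by an $\R$-test configuration with normal central fiber $M_0$. Every Gromov-Hausdorff limit of the $\omega_j$ is homeomorphic to a normal variety in the closure of the projective orbit of $M_0$.
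\item $\rho$ is shadowed by metrics with bounded diameter and bounded Ricci curvature if and only if it is induced by a special $\R$-test configuration.\footnote{The central fiber is klt and the degeneration is $\mathbb{Q}$-Gorenstein, see Definition~\ref{special}.}
\item $\rho$ is shadowed by metrics with bounded diameter and bounded Riemannian curvature if and only if it is induced by a simple $\R$-test configuration, that is, one with smooth central fiber.
\end{enumerate}
\end{thm}

No regularity of the ray is assumed, and the bounds are needed only along a sequence of times. In particular, all rays with bounded geometry in the sense of Chen~\cite{Chen} are algebraic. Section 7 shows that neither hypothesis in (1) can be dropped, and that even bounded curvature and diameter $O(\log t_j)$ are not enough.

Behind Theorem~\ref{main} is a criterion which covers arbitrary central fibers, and which supplies the canonical construction. Let $\cB_k$ be the finite dimensional space of Fubini-Study potentials of level $k$. In Section 3, we prove

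\begin{thm}\label{criterion}
A geodesic ray $\rho$ is induced by an $\R$-test configuration if and only if $\liminf_{t\to\infty}t^{-1}d_1(\rho(t),\cB_k)=0$ for some $k$ with $kL$ very ample. In that case it is induced by any basis of $H^0(M,kL)$ adapted to the filtration
\[
F^\lambda(\rho)=\{s:\ e^{2\lambda t}|s|^2\le C_s\,e^{k\rho(t)}\text{ on }M\times[0,\infty)\},
\]
with the jumping numbers as weights.
\end{thm}

Chen and Tang suggested that geodesic rays may detect instabilities which test configurations miss. The next theorem restricts where this can happen.

\begin{thm}\label{stab}
Suppose $(M,L)$ is K-polystable and $\rho$ is as in Theorem~\ref{main}(1). Then $\yen(\rho)\ge0$, and equality holds only if $\rho$ is parallel to a ray generated by a holomorphic vector field.
\end{thm}

By \cite[Theorem A$'$]{BJ}, a manifold with no cscK metric has a ray violating this conclusion. On Liu's example, no such ray is shadowed by metrics with bounded diameter and a Ricci lower bound. We also obtain finite generation for the optimal destabilizing ray of Xia~\cite{Xia}; compare the discussion of the Calabi flow with bounded geometry in~\cite{CSW}.

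\begin{thm}\label{calabi}
Suppose the weak Calabi flow in $c_1(L)$ has positive limiting speed. Suppose that, along some sequence of times tending to infinity, it consists of K\"ahler metrics with bounded diameter and Ricci curvature bounded below. Then the optimal destabilizing ray is induced by an $\R$-test configuration with normal central fiber.
\end{thm}

Our last result concerns smooth regular rays. Chen and Tang pointed to the periodicity of the Monge-Amp\`ere foliation as a feature of rays from test configurations, but doubted that it suffices to construct one. It does suffice, if the leaves have a common period. In Section 6, we prove

\begin{thm}\label{periodic}
For a smooth regular geodesic ray $\rho$, the following are equivalent.
\begin{enumerate}
\item The foliation is periodic.
\item For some $b>0$ and $c\in\R$, the ray $\rho(bt)+ct$ is induced by a test configuration.
\item For some $b>0$ and $c\in\R$, the ray $\rho(bt)+ct$ is induced by a simple test configuration, and extends smoothly over its total space.
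\end{enumerate}
Moreover, if a normal test configuration has a reduced and singular central fiber, then the ray it induces from any initial metric is not smooth regular.
\end{thm}

Thus the failure of smoothness which Chen and Tang found in toric examples is a general phenomenon.

The geometric input for Theorem~\ref{main} is the partial $C^0$ estimate of Donaldson-Sun~\cite{DS1}, in the form due to Liu-Sz\'ekelyhidi~\cite{LS}. Its conclusion has the shape of the two-step degenerations of Donaldson-Sun~\cite{DS2} and Chen-Sun-Wang~\cite{CSW}. There the filtration is obtained from a self-similar limit; here no equation is imposed on the metrics, and the convexity of geodesics is used instead. The determinant argument in Section 3 is akin to Berndtsson's treatment of negatively curved families of norms~\cite{Ber}. Other borrowed arguments are credited where they are used.

We do not determine exactly which normal central fibers arise in Theorem~\ref{main}(1). Nor do we know whether a smooth regular ray induced by irrational weights must have a smooth central fiber.

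\section{Preliminary}
\subsection{Geodesic rays in K\"ahler potential space}
We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric(\omega)=-dd^c\log\omega^n$. Fix a hermitian metric $h$ on $L$ with K\"ahler curvature form $\omega$, and put $\omega_\phi=\omega+dd^c\phi$. Pointwise norms of sections are taken with $h$ unless stated otherwise. The letter $C$ denotes constants independent of $j$ and $t$.

Let $(\cE^1,d_1)$ be the space of $\omega$-plurisubharmonic ($\omega$-psh) functions of finite energy, and $E$ the Monge-Amp\`ere energy. A path $\phi(t)$ is a subgeodesic if $\omega+dd^c\phi\ge0$ as a current in the variables $(x,\tau)$, where $\tau=t+i\theta$. We use the following facts from \cite{Dar,BDL}.
\begin{itemize}
\item[(G1)] $d_1(\phi,\psi)$ is uniformly comparable to $\int|\phi-\psi|(\omega_\phi^n+\omega_\psi^n)$, and equals $E(\phi)-E(\psi)$ when $\phi\ge\psi$. Convergence in $d_1$ implies convergence in $L^1$.
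\item[(G2)] Two points of $\cE^1$ are joined by a geodesic of constant speed, which dominates every subgeodesic with smaller boundary values. $E$ is affine on geodesics and convex on subgeodesics.
\item[(G3)] The distance between two geodesics is a convex function of $t$.
\end{itemize}
A geodesic ray is a geodesic $\rho:[0,\infty)\to\cE^1$ starting at a smooth K\"ahler potential. Changing $h$, we assume $\rho(0)=0$. Two rays are parallel if their distance is bounded. If $\cK$ is the K-energy, then $\yen(\rho)=\lim_{t\to\infty}\cK(\rho(t))/t$.

\begin{defn}
$\rho$ is shadowed by the K\"ahler metrics $\omega_j=\omega+dd^c\psi_j$ if the potentials $\psi_j$ and times $t_j\to\infty$ can be chosen so that $d_1(\rho(t_j),\psi_j)=o(t_j)$.
\end{defn}

\subsection{Test configurations with real weights}
Let $kL$ be very ample and $V_k=H^0(M,kL)$, of dimension $N+1$. A hermitian norm $H$ on $V_k$, with orthonormal basis $(s_i)$, defines the potential $\FS(H)=\frac1k\log\sum|s_i|^2$. These potentials form $\cB_k$.

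An \emph{$\R$-test configuration} is given by a basis $(s_i)$ of some $V_k$ and real weights $A=\operatorname{diag}(\lambda_i)$. It determines embeddings and an \emph{algebraic ray}
\[
\iota_\tau=[e^{\lambda_0\tau}s_0:\dots:e^{\lambda_N\tau}s_N],\qquad
\beta_A(t)=\frac1k\log\sum e^{2\lambda_it}|s_i|^2 .
\]
The algebraic ray is a subgeodesic. Put $M(t)=\iota_t(M)$. Let $Z$ be the closure of the $PGL(N+1)$ orbit of $M$ in the Hilbert scheme, with its reduced structure. The \emph{central fiber} is $M_0=\lim_{t\to\infty}M(t)\in Z$. For integer weights, the images of the $\iota_\tau$ close up to a test configuration $\cM\subset\PP^N\times\C$ over the line with coordinate $z=e^{-\tau}$.

\begin{defn}
The $\R$-test configuration \emph{induces} $\rho$ if $d_1(\rho(t),\beta_A(t))=o(t)$.
\end{defn}

By (G3), at most one ray from a given point is induced. For integer weights it is the ray of \cite{PS1,CT}.

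\begin{lem}\label{cone}
$M(t)$ converges to $M_0$ exponentially fast. Let $\mathfrak a$ be the smallest rational space of diagonal matrices containing $A$. All $A'\in\mathfrak a$ near $A$ have central fiber $M_0$, and have the same eigenspaces as $A$, in the same order.
\end{lem}
\begin{proof}
Embed $Z$ equivariantly in the projective space of a representation, and decompose a vector representing $M$ into weight vectors of the diagonal torus. Then $M_0$ is represented by the sum of the components of largest $A$-weight, and the others are exponentially smaller. A rational linear form which vanishes at $A$ vanishes on $\mathfrak a$, and finitely many strict inequalities persist near $A$.
\end{proof}

\begin{defn}\label{special}
We call $Y\in Z$ a \emph{log terminal point} if $Y$ is a klt variety and, over a neighborhood of $Y$ in $Z$, the fibers are normal and some power of the relative canonical bundle extends from the smooth locus of the universal family as a line bundle. An $\R$-test configuration is \emph{special} if $M_0$ is a log terminal point, and \emph{simple} if $M_0$ is smooth.
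\end{defn}

The smooth points, the normal points and the log terminal points form invariant open subsets of $Z$. The next lemma shows that, for integer weights, special has its usual meaning: $\cM$ is $\mathbb{Q}$-Gorenstein and $M_0$ is klt.

\begin{lem}\label{hull}
Let $(T,0)\to Z$ be a map from a smooth curve, sending $0$ to $Y$ and $T-0$ into the orbit of $M$. Then $Y$ is a log terminal point if and only if $Y$ is a klt variety and the total space $\cY\to T$ is $\mathbb{Q}$-Gorenstein.
\end{lem}
\begin{proof}
Necessity is clear. Conversely, let $mK_{\cY}$ be Cartier. By Koll\'ar's theorem on hulls \cite[Chapters 3 and 9]{Kol}, the normal locus of $Z$ has a decomposition into locally closed pieces with the following property. A map from a connected scheme factors through one piece exactly when the $m$-th reflexive power of the relative canonical sheaf of the pulled back family is flat and commutes with base change. Hence $T$ maps into one piece, and the orbit of $M$ lies in the same piece. This piece is dense and locally closed, so it is open. The flat sheaf over it is invertible on $Y$, and therefore over a neighborhood of $Y$.
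\end{proof}

\subsection{The partial $C^0$ estimate}
We quote the following from \cite{LS}; the case of bounded Ricci curvature is in \cite{DS1}.

\begin{thm}\label{LS}
Let $\omega_j=\omega+dd^c\psi_j$ have bounded diameter and Ricci curvature bounded below. There is $k$ with the following properties. If $H_j$ is the $L^2$ norm on $V_k$ defined by $he^{-\psi_j}$ and $\omega_j^n$, then $|\psi_j-\FS(H_j)|\le C$. The maps $\iota_j:(M,\omega_j)\to\PP^N$ given by $H_j$-orthonormal bases are uniformly Lipschitz embeddings. Along a subsequence, $\iota_j(M)$ converges in $Z$ to a normal variety $M_\infty$, and $\iota_j$ converges to a homeomorphism from the Gromov-Hausdorff limit onto $M_\infty$.
\end{thm}

\section{Test configuration from a geodesic ray}
\subsection{A mean value inequality}
\begin{lem}\label{mean}
Let $Y\subset\PP^N$ be a compact submanifold of dimension $n$ and degree $d$. Every nonnegative $\omega_{\FS}$-psh function $u$ on $Y$ satisfies
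\[
\sup u\le C(n,d)\Big(1+\int_Yu\,\omega_{\FS}^n\Big).
\]
Consequently there is $C_k$ such that, for all $\phi\in\cE^1$ and $\psi\in\cB_k$,
\begin{equation}\label{upper}
\sup(\phi-\psi)\le C_k\,(1+d_1(\phi,\psi)).
\end{equation}
\end{lem}
\begin{proof}
Take unitary affine coordinates $w$ centered at $p\in Y$. The function $u+|w|^2$ is psh and nonnegative on $Y\cap\{|w|<1\}$. The mean value inequality on analytic sets gives
\[
u(p)\le\int_{Y\cap\{|w|<1\}}(u+|w|^2)(dd^c|w|^2)^n .
\]
On the unit ball $dd^c|w|^2\le4\omega_{\FS}$, which proves the first claim. For the second, embed $M$ so that $\omega_{\FS}$ restricts to $k\omega_\psi$. Apply the first claim to $k\max(\phi-\psi,0)$ and use (G1).
\end{proof}

\subsection{The construction}
For a bounded potential $\psi$, let $\|s\|_\psi=\sup|s|e^{-k\psi/2}$ be the sup norm on $V_k$. One always has $\|s\|_{\FS(H)}\le\|s\|_H$.

\begin{prop}\label{key}
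Let $H_j$ be hermitian norms on $V_k$, let $\psi_j=\FS(H_j)$, and let $t_j\to\infty$. Assume
\[
d_1(\rho(t_j),\psi_j)=o(t_j),\qquad \|s\|_{H_j}\le C\|s\|_{\psi_j}\quad(s\in V_k).
\]
Fix a hermitian norm $H_0$ on $V_k$. There is an $H_0$-self-adjoint operator $A$, with orthonormal eigenbasis $(s_i)$ and eigenvalues $\lambda_i$, such that:
\begin{enumerate}
\item[(a)] $\|s\|_{H_j}=e^{o(t_j)}\|e^{-t_jA}s\|_{H_0}$, uniformly in $s$.
\item[(b)] $\beta_A(t)-C\le\rho(t)\le\beta_A(t)+o(t)$. In particular $A$ induces $\rho$.
\item[(c)] $F^\lambda(\rho)$ is the span of the $s_i$ with $\lambda_i\ge\lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\|s\|_{H_j}=\|e^{-t_jA_j}s\|_{H_0}$ with $A_j$ self-adjoint. For a self-adjoint operator $B$, let $\beta_B$ be the algebraic ray of an orthonormal eigenbasis. Then $\beta_{A_j}(0)=\FS(H_0)$ and $\beta_{A_j}(t_j)=\psi_j$.

Since $\rho$ has constant speed, $d_1(\psi_j,\FS(H_0))\le Ct_j$. Using (\ref{upper}) in both directions, we get $|\psi_j-\FS(H_0)|\le Ct_j$. So the sup norms of these two potentials agree within a factor $e^{Ct_j}$. By hypothesis the same holds for $H_j$ and $H_0$. Thus $A_j$ is bounded, and we pass to a subsequence with $A_j\to A$.

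Let $\gamma_j:[0,t_j]\to\cE^1$ be the geodesic from $0$ to $\psi_j$, and put $C_0=\sup|\FS(H_0)|$. By (G2), $\beta_{A_j}(t)-C_0\le\gamma_j(t)$. By (G3), for fixed $t$,
\[
d_1(\gamma_j(t),\rho(t))\le\frac t{t_j}\,d_1(\psi_j,\rho(t_j))\longrightarrow0 .
\]
Passing to the limit gives $\beta_A(t)-C_0\le\rho(t)$ for \emph{all} $t$. We now return to the time $t_j$. By (\ref{upper}),
\begin{equation}\label{chain}
\beta_A(t_j)-C_0\le\rho(t_j)\le\psi_j+o(t_j).
\end{equation}
Therefore
\[
\|e^{-t_jA_j}s\|_{H_0}\le C\|s\|_{\psi_j}\le e^{o(t_j)}\|s\|_{\beta_A(t_j)}\le e^{o(t_j)}\|e^{-t_jA}s\|_{H_0}.
\]
So all singular values of $e^{-t_jA_j}e^{t_jA}$ are at most $e^{o(t_j)}$. Their product is $e^{t_j\tr(A-A_j)}=e^{o(t_j)}$. Hence they are all at least $e^{-o(t_j)}$, which is (a).

It follows that $|\psi_j-\beta_A(t_j)|=o(t_j)$. The function
\[
D(t)=d_1(\rho(t),\beta_A(t)-C_0)=E(\rho(t))-E(\beta_A(t)-C_0)
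\]
is nonnegative and concave, and $D(t_j)=o(t_j)$. Thus $D(t)=o(t)$, and (\ref{upper}) gives the upper bound in (b).

If $\lambda_i\ge\lambda$, then $e^{2\lambda t}|s_i|^2\le e^{k\beta_A(t)}$, so $s_i\in F^\lambda(\rho)$ by (b). Conversely, if $s\in F^\lambda(\rho)$, then (\ref{chain}) gives $\|s\|_{\psi_j}\le e^{-\lambda t_j+o(t_j)}$. By (a), $s$ has no component along an $s_i$ with $\lambda_i<\lambda$. This proves (c). Finally, (c) determines $A$, so no subsequence was needed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
Necessity is clear, since $\beta_A(t)\in\cB_k$. Conversely, let $\psi_j\in\cB_k$ satisfy $d_1(\rho(t_j),\psi_j)=o(t_j)$. By John's theorem there is a hermitian norm $H_j$ with
\[
\|s\|_{\psi_j}\le\|s\|_{H_j}\le\sqrt{N+1}\,\|s\|_{\psi_j}.
\]
For any hermitian norm $H$ we have $e^{k\FS(H)}=\sup_{s\ne0}|s|^2/\|s\|_H^2$. So the first inequality gives $\FS(H_j)\le\psi_j$. Writing $\psi_j=\FS(H_j')$, the second gives $\|s\|_{H_j}\le\sqrt{N+1}\|s\|_{H_j'}$, so $\FS(H_j)\ge\psi_j-C$. Proposition~\ref{key} therefore applies to $H_j$. Two bases adapted to the same filtration give algebraic rays with bounded difference.
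\end{proof}

\section{Curvature and the central fiber}
\subsection{Ricci lower bound and bounded curvature}\label{lower}
\begin{proof}[Proof of Theorem~\ref{main}(1) and (3)]
Let $\omega_j=\omega+dd^c\psi_j$ shadow $\rho$, and take $k$, $H_j$, $\iota_j$, $M_\infty$ as in Theorem~\ref{LS}. An $L^2$ norm is bounded by a multiple of the sup norm, and $|\psi_j-\FS(H_j)|\le C$. So Proposition~\ref{key} applies. It gives an $\R$-test configuration inducing $\rho$, which does not depend on the subsequence defining $M_\infty$.

By part (a) of that proposition, $\iota_j(M)=g_jM(t_j)$ for matrices $g_j$ with $\|g_j^{\pm1}\|\le e^{o(t_j)}$. In the projective embedding of $Z$, such a matrix acts with Lipschitz constant $e^{o(t_j)}$. By Lemma~\ref{cone},
\[
\operatorname{dist}(g_jM_0,\iota_j(M))\le e^{o(t_j)}\operatorname{dist}(M_0,M(t_j))\le e^{o(t_j)-ct_j}\longrightarrow0 .
\]
Hence $M_\infty$ lies in the closure of the orbit of $M_0$, and
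\begin{equation}\label{open}
\text{every invariant open subset of $Z$ containing $M_\infty$ contains $M_0$.}
\end{equation}
In particular $M_0$ is normal, which proves (1). We note for later use that $M_0$ lies in no hyperplane. Indeed $\|s\|_{H_j}\le C\|s\|_{\FS(H_j)}$ shows this for $M_\infty$, and (\ref{open}) applies.

If the curvature of $\omega_j$ is bounded, then by Cheeger-Gromov compactness the limit is a complex manifold. The homeomorphism onto the normal variety $M_\infty$ is holomorphic, hence biholomorphic. So $M_0$ is smooth by (\ref{open}). Conversely, if $M_0$ is smooth, then $M(t)$ converges smoothly to $M_0$. The metrics $\omega_{\beta_A(t)}$ then have bounded curvature and diameter, and they shadow $\rho$. This proves (3).
\end{proof}

\subsection{Two estimates}
The first is an argument of Fu-Guo-Song~\cite{FGS}.

\begin{lem}\label{diam}
Let $(M,\omega')$ be K\"ahler with volume $V$ and $\Ric(\omega')\ge-\Lambda\omega'$, and let $p>1$. Suppose that every smooth solution of $(\omega'+dd^cu)^n=G\omega'^n$ with $\|G\|_{L^p(\omega'^n)}\le V^{1/p}+1$ has $\osc u\le K$. Then the diameter is bounded in terms of $n,V,\Lambda,p,K$.
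\end{lem}
\begin{proof}
If the diameter is large, there are many disjoint balls of radius $3$, so one of them, $B(x,3)$, has small volume $\vartheta$. Let $0\le\zeta\le1$ be supported in it and equal to $1$ on $B(x,2)$. Put $G=c(1+\vartheta^{-1/p}\zeta)$, where $c$ normalizes the mass; for small $\vartheta$ we have $\frac12\le c\le1$. Solve for $u$ by Yau's theorem. Then $\osc u\le K$, while on $B(x,2)$
\[
\tr_{\omega'}dd^cu\ge nG^{1/n}-n\ge n(\vartheta^{-1/p}/2)^{1/n}-n .
\]
The function $u-(K+1)\operatorname{dist}(x,\cdot)^2$ has an interior maximum on $B(x,1)$. At that point Laplacian comparison, in the barrier sense, bounds $\tr_{\omega'}dd^cu$ from above. So $\vartheta$ is bounded below.
\end{proof}

\begin{lem}\label{schwarz}
Let $\kappa:(M,\omega')\to\PP^r$ be holomorphic. Suppose that $\Ric(\omega')\ge-K(\omega'+\kappa^*\omega_{\FS})$ and $\kappa^*\omega_{\FS}\le K\omega'+dd^cf$ with $|f|\le K$. Then $\kappa^*\omega_{\FS}\le C(n,K)\,\omega'$.
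\end{lem}
\begin{proof}
Put $e=\tr_{\omega'}\kappa^*\omega_{\FS}$ and $\Delta=\tr_{\omega'}dd^c$. The Chern-Lu inequality gives $\Delta\log e\ge-C_1-C_1e$, and $\Delta f\ge e-nK$. Apply the maximum principle to $\log e+(C_1+1)f$.
\end{proof}

\subsection{One side of the correspondence: bounded Ricci curvature}
We prove the ``only if'' part of Theorem~\ref{main}(2). Keep the notation of Section~\ref{lower}, and assume $-\Lambda\omega_j\le\Ric(\omega_j)\le\Lambda\omega_j$. By (\ref{open}) it suffices to show that $M_\infty$ is a log terminal point. Write
\[
\eta_j=\tfrac1k\iota_j^*\omega_{\FS},\qquad\omega_j=\eta_j+dd^cf_j,\qquad|f_j|\le C .
\]

\medskip\noindent{\bf Step 1: pluricanonical sections.}
Fix a multiple $a\ge\Lambda+1$ of $k$, and put $L'=K_M+aL$. The metrics $he^{-\psi_j}$ and $\omega_j$ define a metric $h_j'$ on $L'$, with curvature
\[
\chi_j=a\omega_j-\Ric(\omega_j),\qquad\omega_j\le\chi_j\le2a\omega_j .
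\]
We have no control of the Ricci curvature of $\chi_j$, so we replace it. By the Aubin-Yau theorem there is a K\"ahler form $\omega_j'=\chi_j+dd^cv_j$ with
\[
\omega_j'^n=e^{v_j+af_j}\omega_j^n .
\]
The maximum principle gives $|v_j|\le C$. Differentiating the equation,
\[
\Ric(\omega_j')=-\omega_j'+a\eta_j\ge-\omega_j' .
\]
The metrics $\omega_j$, and hence $\chi_j$, have uniform Sobolev and Poincar\'e constants. Yau's Moser iteration therefore bounds the oscillation of solutions of $(\chi_j+dd^cw)^n=G\chi_j^n$ in terms of $\|G\|_{L^{2n}(\chi_j^n)}$. Since $v_j$ is bounded and $\omega_j'^n$ is comparable to $\chi_j^n$, Lemma~\ref{diam} applies to $\omega_j'$ with $p=2n$. So $\omega_j'$ has bounded diameter.

Now apply Theorem~\ref{LS} to $(M,L',\omega_j')$. As $v_j$ is bounded, we obtain an integer $m$ and bases $(\sigma_{j,\alpha})$ of $H^0(M,mL')$ with
\begin{equation}\label{canon}
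C^{-1}\le\sum_\alpha|\sigma_{j,\alpha}|^2_{h_j'^m}\le C .
\end{equation}
Let $\kappa_j:M\to\PP^{N'}$ be the corresponding embeddings. By (\ref{canon}), $\kappa_j^*\omega_{\FS}-m\chi_j$ has a bounded potential. Lemma~\ref{schwarz} shows that $\kappa_j$ is uniformly Lipschitz with respect to $\omega_j$.

\medskip\noindent{\bf Step 2: the degeneration is $\mathbb{Q}$-Gorenstein.}
Along a subsequence, $(\iota_j,\kappa_j)(M)$ converges to a point $\Gamma$ in the Hilbert scheme of $\PP^N\times\PP^{N'}$. Both maps are uniformly Lipschitz, and $\iota_j$ converges to a homeomorphism. So the support of $\Gamma$ is the graph of a continuous map $\kappa_\infty:M_\infty\to\PP^{N'}$. Since $M_\infty$ is normal, $\Gamma_{\rm red}\to M_\infty$ is an isomorphism. The cycle of $\Gamma$ projects to the cycle of $M_\infty$, so $\Gamma$ is generically reduced.

The subvarieties $(\iota_j,\kappa_j)(M)$ lie in one orbit of $PGL\times PGL$. Choose a smooth curve $(T,0)$ mapping to the closure of this orbit, with $0\mapsto\Gamma$ and $T-0$ mapping into the orbit. After a finite cover and shrinking $T$, the family $\cY\to T$ is a product over $T-0$. By Hironaka's lemma \cite[III.9.11]{Har}, $\Gamma$ is reduced and $\cY$ is normal. Thus $\Gamma\cong M_\infty$, and the first projection identifies $\cY$ with the family over a curve in $Z$ through $M_\infty$.

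The line bundle $\cO(-ma/k,1)$ restricts to $mK_M$ on the fibers over $T-0$. So it differs from $mK_{\cY}$ by a divisor supported on fibers. All fibers are reduced and irreducible, so this divisor is Cartier. Hence $mK_{\cY}$ is Cartier.

\medskip\noindent{\bf Step 3: $M_\infty$ is klt.}
View the $\sigma_{j,\alpha}$ as sections of $mK\otimes\cO(ma/k)$ on $\iota_j(M)$. With the Fubini-Study metric on $\cO(1)$, they define the volume form $\nu_j=(\sum|\sigma_{j,\alpha}|^2)^{1/m}$. By (\ref{canon}) it is comparable to $\omega_j^n$. So its mass is bounded, and $\nu_j\ge c\,\eta_j^n$ since $\iota_j$ is uniformly Lipschitz.

Over compact subsets of $M_\infty^{\rm reg}$ the varieties $\iota_j(M)$ converge smoothly. The mass bound lets us take holomorphic limits $\sigma_\alpha$ there. They have no common zero, they define $\kappa_\infty$, and $\int(\sum|\sigma_\alpha|^2)^{1/m}<\infty$ by Fatou's lemma. They therefore identify $mK_{M_\infty}\otimes\cO(ma/k)$ with $\kappa_\infty^*\cO(1)$, and at every point of $M_\infty$ one of them is a local generator. So a local generator of $mK_{M_\infty}$ has locally finite $L^{2/m}$ norm, which means that $M_\infty$ is klt \cite[Lemma 6.4]{EGZ}. By Lemma~\ref{hull}, it is a log terminal point. \qed

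\subsection{The other side of the correspondence}
Now let $\rho$ be induced by a special $\R$-test configuration with weights $A$. For $Y\in Z$ near $M_0$, write $\eta=\frac1k\omega_{\FS}|_Y$. Let $\mathcal N$ be the line bundle extending the $m$-th power of the relative canonical bundle. Choose sections $\sigma_\alpha$ generating $\mathcal N\otimes\cO(b)$, for some $b$, over a neighborhood of $M_0$ in $Z$. They define volume forms $\mu_Y=(\sum|\sigma_\alpha|^2)^{1/m}$ on $Y^{\rm reg}$. The local potentials of $\Ric(\mu_Y)$ are restrictions of fixed smooth functions on an ambient space, so
\begin{equation}\label{ricmu}
-C\eta\le\Ric(\mu_Y)\le C\eta .
\end{equation}
Put $F_Y=\mu_Y/\eta^n$.

\begin{lem}\label{Lp}
There are $\epsilon>0$, rational weights $A_j\to A$ and times $t_j\to\infty$ such that the varieties $Y_j=e^{t_jA_j}M$ converge to $M_0$ and $\int_{Y_j}F_{Y_j}^{1+\epsilon}\eta^n\le C$.
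\end{lem}
\begin{proof}
Take $A_j$ rational in the space $\mathfrak a$ of Lemma~\ref{cone}, and let $\cM$ be the test configuration of an integral multiple of $A_j$. Let $I$ be the ideal on $\cM$ generated by the coefficients, in a local frame of $\mathcal N$, of the $m$-th powers of the forms $dw_{i_1}\wedge\dots\wedge dw_{i_n}$ in affine coordinates. Then $F$ is $|I|^{-2/m}$ times a bounded factor, which is continuous on a log resolution of $I$. The restriction $I_0$ of $I$ to $M_0$ is independent of $j$. Choose $\epsilon$ so that $(M_0,I_0^{\epsilon/m})$ is klt. Then $\int_{M_0}F^\epsilon\mu$ is finite.

By inversion of adjunction, $(\cM,M_0,I^{\epsilon/m})$ is plt near $M_0$. In local coordinates on a log resolution, the measure $F^\epsilon\mu\wedge|dz/z|^2$ is a continuous function times $\prod|y_i|^{2a_i}|dy_i/y_i|^2$. All $a_i$ are positive, except that $a_0=0$ for the strict transform $\{y_0=0\}$ of $M_0$. In a chart meeting the strict transform, $z=y_0\prod_{i\ge1}y_i^{b_i}$, and we use $y_1,\dots,y_n$ as coordinates on the fibers. The fiber integrals then converge as $z\to0$, by dominated convergence. In the other charts they are bounded by a positive power of $|z|$. Hence
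\[
\lim_{t\to\infty}\int_{e^{tA_j}M}F^\epsilon\mu=\int_{M_0}F^\epsilon\mu .
\]
The right side does not depend on $j$, and it suffices to take $t_j$ large.
\end{proof}

\begin{lem}\label{skoda}
There is $\alpha>0$ such that $\int_{Y_j}e^{-\alpha\phi}\eta^n\le C$ for large $j$ and all $\eta$-psh functions $\phi$ on $Y_j$ with $\sup\phi=0$.
\end{lem}
\begin{proof}
Lemma~\ref{mean}, applied to $k\max(\phi+R,0)$ with a large fixed $R$, shows that $\{\phi>-R\}$ has volume bounded below. The manifold $M_0^{\rm reg}$ is connected, and $Y_j$ converges smoothly over its compact subsets, which exhaust the volume. By local compactness of psh functions, $\phi$ is bounded in $L^1$ on the part of $Y_j$ lying over any fixed compact subset of $M_0^{\rm reg}$.

By compactness of the space of tangent $n$-planes, there are finitely many linear projections $\pi$ to $\PP^n$, with centers disjoint from $M_0$, such that $\eta^n\le C\sum\pi^*\omega_{\FS}^n$ on $Y_j$. For each of them, $\pi^*\omega_{\FS}=\omega_{\FS}+dd^cg$ with $g$ bounded near $M_0$. So $\phi'=k\phi-g-C$ is negative and $\pi^*\omega_{\FS}$-psh. Its sum over the fibers, $\pi_*\phi'$, is $d\,\omega_{\FS}$-psh on $\PP^n$, where $d=\deg M_0$. Over a small ball on which $\pi|_{M_0}$ is a covering, the $L^1$ bound above shows $\sup\pi_*\phi'\ge-C$. Since $\phi'\ge(\pi_*\phi')\circ\pi$,
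\[
\int_{Y_j}e^{-\alpha\phi'}\pi^*\omega_{\FS}^n\le d\int_{\PP^n}e^{-\alpha\pi_*\phi'}\omega_{\FS}^n\le C
\]
for small $\alpha$, by the uniform Skoda estimate on $\PP^n$.
\end{proof}

We recall Ko{\l}odziej's estimate in the uniform form of \cite[Theorem A]{DGG}. Let $\nu$ be a probability measure with $\int e^{-\alpha(\phi-\sup\phi)}d\nu\le K$ for all $\eta$-psh $\phi$. If the normalized Monge-Amp\`ere measure of $u$ is $G\nu$, with $\|G\|_{L^2(\nu)}\le K$, then $\osc u$ is bounded in terms of $n,\alpha,K$.

By Lemmas~\ref{Lp} and~\ref{skoda} and H\"older's inequality, the measures $\mu_{Y_j}$ satisfy a uniform exponential bound of this kind. Their masses are bounded above, and also below by smooth convergence on $M_0^{\rm reg}$. Use Yau's theorem to solve
\[
\omega_j=\eta+dd^cu_j,\qquad\omega_j^n=c_j\mu_{Y_j},\qquad\sup u_j=0 .
\]
Then $|u_j|\le C$, and the oscillation hypothesis of Lemma~\ref{diam} holds for $\omega_j$ with $p=2$. Since $\Ric(\omega_j)=\Ric(\mu_{Y_j})$, Lemma~\ref{schwarz} and (\ref{ricmu}) give $\eta\le C\omega_j$. By (\ref{ricmu}) again, the Ricci curvature of $\omega_j$ is bounded. By Lemma~\ref{diam}, so is the diameter. Finally, viewed on $M$, the metric $\omega_j$ has the potential
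\[
\beta_{A_j}(t_j)+u_j=\beta_A(t_j)+O(1+t_j|A_j-A|)=\beta_A(t_j)+o(t_j).
\]
So the $\omega_j$ shadow $\rho$. This completes the proof of Theorem~\ref{main}. \qed

\section{$\yen$ invariant, stability and the Calabi flow}
\subsection{K-stability}
We normalize the Donaldson-Futaki invariant to be nonnegative on K-semistable manifolds. By Paul's theorem \cite{Paul,BHJ}, the K-energy on $\cB_k$ is, up to a bounded function, a linear combination of logarithms of norms of vectors in representations of $GL(N+1)$. So, for a fixed basis,
\[
\ell(A)=\lim_{t\to\infty}\cK(\beta_A(t))/t
\]
exists and is continuous in $A$. For rational weights with reduced central fiber, $\ell(A)$ is a fixed positive multiple of the Donaldson-Futaki invariant \cite{BHJ}.

\begin{proof}[Proof of Theorem~\ref{stab}]
Take $A$ and $M_0$ from Section~\ref{lower}. Put $\eta=\omega_{\beta_A(t)}$ and $u=\rho(t)-\beta_A(t)$, so that $\sup|u|=o(t)$ by Proposition~\ref{key}(b). The Chen-Tian formula with base point $\eta$ writes $\cK(\rho(t))-\cK(\beta_A(t))$ as a nonnegative entropy plus constant multiples of integrals
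\[
\int u\,\eta_u^p\wedge\eta^{n-p},\qquad\int u\,\Ric(\eta)\wedge\eta_u^p\wedge\eta^{n-1-p},
\]
where $\eta_u=\eta+dd^cu$. Since $k\eta$ is induced from $\PP^N$, the form $(n+1)k\eta-\Ric(\eta)$ is semipositive, and its class is fixed. So these integrals are $O(\sup|u|)$, and $\yen(\rho)\ge\ell(A)$.

For rational $A'\in\mathfrak a$ near $A$, the test configuration has the normal central fiber $M_0$. Its Donaldson-Futaki invariant is that of the action of $A'$ on $M_0$, which is linear in $A'$. By continuity, $\ell$ is linear and nonnegative on a neighborhood of $A$ in $\mathfrak a$. Hence $\yen(\rho)\ge0$.

If $\yen(\rho)=0$, then $\ell$ vanishes on this neighborhood, so the test configuration of $A'$ is a product. Since $M_0$ lies in no hyperplane, the sections $z^{-\lambda_i'}s_i$ (with $A'$ scaled to be integral) trivialize the direct image of $\cO(1)$. The product structure therefore gives a basis of $V_k$, adapted to the filtration of $A'$, which embeds $M$ onto $M_0$. By Lemma~\ref{cone}, it is also adapted to the filtration of $A$. As $e^{\tau A}$ preserves $M_0$, the algebraic ray of this basis is the geodesic ray generated by a holomorphic vector field. Its distance from $\rho(t)$ is $o(t)$, so it is bounded by (G3).
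\end{proof}

\subsection{The Calabi flow}
The weak Calabi flow $\phi(t)$ is the gradient flow of $\cK$ in the CAT(0) space $(\cE^2,d_2)$, see \cite{BDL}. It satisfies
\begin{equation}\label{evi}
\tfrac12\tfrac d{dt}d_2(\phi(t),\psi)^2\le\cK(\psi)-\cK(\phi(t))
\end{equation}
for all $\psi$, and its speed decreases to a limit $m$. When $m>0$, Xia~\cite{Xia} shows that there is a unique ray $\rho$ from $0$ with unit $d_2$-speed and $\yen(\rho)=-m$. This is the optimal destabilizing ray.

\begin{proof}[Proof of Theorem~\ref{calabi}]
The flow stays sublinearly close to $\rho$, by a standard argument for CAT(0) spaces which we include. We may assume $\phi(0)=0$, since the flow contracts distances and the argument only concerns errors of size $o(t)$. By convexity, $\cK(\rho(s))\le\cK(0)-ms$. Integrating (\ref{evi}) with $\psi=\rho(s)$ gives
\[
d_2(\phi(t),\rho(s))^2-s^2\le-2mst+C(t),
\]
with $C(t)$ independent of $s$. For $r<s$, the CAT(0) inequality reads
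\[
d_2(\phi(t),\rho(r))^2\le\Big(1-\frac rs\Big)d_2(\phi(t),0)^2+\frac rs\big(d_2(\phi(t),\rho(s))^2-s^2\big)+r^2 .
\]
Take $r=mt$ and let $s\to\infty$. Since $d_2(\phi(t),0)\le mt+o(t)$,
\[
d_2(\phi(t),\rho(mt))^2\le d_2(\phi(t),0)^2-m^2t^2\le o(t^2).
\]
As $d_1\le Cd_2$, the given metrics shadow $\rho$, and Theorem~\ref{main}(1) applies.
\end{proof}

\section{Smooth regular rays and periodic foliations}
\subsection{The foliation}
A ray is \emph{smooth regular} if it is smooth on $M\times[0,\infty)$ and each $\omega_{\rho(t)}$ is K\"ahler. We recall the picture of Semmes and Donaldson, see \cite{Don,CT}. The form $\Omega=\omega+dd^c\rho$ on $M\times\{\operatorname{Re}\tau\ge0\}$ has rank $n$. The leaves of its kernel are graphs of holomorphic maps $\tau\mapsto u_\tau(x)$ with $u_0(x)=x$. The map $(x,\tau)\mapsto(u_\tau(x),\tau)$ is a diffeomorphism which pulls $\Omega$ back to $\omega$. Since $\Omega$ is independent of $\theta$, the maps $\Phi_\theta=u_{i\theta}$ form a flow, and
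\[
u_{\tau+i\theta}=u_\tau\circ\Phi_\theta .
\]
This is the hamiltonian flow of $\dot\rho(0)$, up to a constant factor. The foliation is \emph{periodic} if $\Phi_\theta={\rm id}$ for some $\theta>0$.

Let $J_\tau$ be the pull back of the complex structure by $u_\tau$. It is compatible with $\omega$, and we write $g_\tau$ for the associated metric. At each $x$, its $(1,0)$-forms are spanned by the differentials $d_x(\zeta^\alpha\circ u_\tau)$, where $\zeta^\alpha$ are holomorphic coordinates. So $J_\tau(x)$ is a holomorphic function of $\tau$ with values in the Siegel space of $T_xM$. The following is the Schwarz lemma for this map.

\begin{lem}\label{harnack}
For real $t\ge1$, we have $g_t\ge t^{-1}g_1$.
\end{lem}
\begin{proof}
Given $0\ne\xi\in T_xM$, choose linear Darboux coordinates $(p,q)$ with $\xi=\partial/\partial q_1$. The $(1,0)$-forms of $J_\tau$ are the components of $W(\tau)dp+i\,dq$, where $W$ is holomorphic and symmetric, and $R=\operatorname{Re}W>0$. Then $g_\tau(\xi,\xi)=(R^{-1})_{11}$, so
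\[
g_\tau(\xi,\xi)^{-1}=\min\{a^TR(\tau)a:\ a\in\R^n,\ a_1=1\}.
\]
Each $a^TR(\tau)a$ is positive and harmonic on the half plane. By Harnack's inequality, its value at $t$ is at most $t$ times its value at $1$.
\end{proof}

\subsection{From a periodic foliation to a test configuration}\label{fill}
We prove $(1)\Rightarrow(3)$ in Theorem~\ref{periodic}. Rescale time so that $\Phi_{2\pi}={\rm id}$. Then $u_\tau$ and $J_\tau$ depend only on $z=e^{-\tau}$, in the punctured closed disc $D-0$.

Describe $J_\tau$ by its Beltrami tensor $\mu(x,z)$ relative to the original complex structure. This is a symmetric tensor of operator norm less than $1$, holomorphic in $z$. By the removable singularity theorem,
\[
\mu(x,z)=\frac1{2\pi i}\int_{|\zeta|=1}\frac{\mu(x,\zeta)}{\zeta-z}\,d\zeta .
\]
So $\mu$ extends smoothly to $M\times D$, and its norm is at most its maximum on $|z|=1$, which is less than $1$. Thus the family of compatible complex structures extends smoothly over $z=0$. Together with the complex structure of $D$, it defines an almost complex structure on $\cM=M\times D$. Over $D-0$ the map $u$ identifies it with the product structure, so it is integrable everywhere. The projection to $D$ is a holomorphic submersion. Rotation of $z$ in the product extends to the holomorphic circle action $(x,z)\mapsto(\Phi_\theta(x),e^{i\theta}z)$.

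Let $\cL$ be the pull back of $(L,h)$, with its connection, under the smooth projection $\cM\to M$. Its curvature $\omega$ is of type $(1,1)$ on $\cM$ and positive on the fibers. So $\cL$ is holomorphic and relatively ample. Over $D-0$, the pull back of $(L,he^{-\rho})$ by $u$ has the same curvature, and agrees with $\cL$ over $z=1$. The two therefore differ by a unitary flat bundle pulled back from $D-0$. Adding $ct$ to $\rho$ multiplies the metric by $|z|^c$, and we choose $c$ to make the holonomy trivial. The two hermitian holomorphic bundles are then isomorphic. The circle action on the second is isometric, so it extends to $\cL$ by Riemann's theorem.

Take $k$ such that $k\cL$ is very ample with no higher cohomology on the central fiber, and $kL$ is very ample on $M$. Choose a basis of weight vectors for the sections on the central fiber. Extend them to nearby fibers and average, to get weight sections $\sigma_i$. Over $z\ne0$, such a section is a holomorphic $V_k$-valued function of $z$ of pure weight. Hence $\sigma_i=z^{-\lambda_i}s_i$, with $\lambda_i\in\mathbb{Z}$ and $(s_i)$ a basis of $V_k$. These sections embed $\cM$ in $\PP^N\times D$ as the test configuration with weights $\lambda_i$, which is therefore simple. Finally
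\[
k(\beta_A-\rho-ct)=\log\sum|\sigma_i|^2_{\cL}
\]
is smooth on $\cM$. \qed

\begin{rem}
Suppose only that $\Phi_\theta$ is contained in a smooth action of a compact torus. Then $\mu(\cdot,\tau)$ is the Poisson integral of boundary values which are bounded in $C^\infty$ and have norm at most some $c<1$. So $g_t$ has bounded geometry, and by Theorem~\ref{main}(3) the ray is induced by a simple $\R$-test configuration.
\end{rem}

\subsection{From a test configuration to a periodic foliation}
The implication $(3)\Rightarrow(2)$ is trivial, and we prove $(2)\Rightarrow(1)$. After a base change and normalization, which rescale time and change the algebraic ray by a bounded function, we may assume that $\cM$ is normal and $M_0$ is reduced. We use the regularity theorem of Phong-Sturm~\cite{PS2} and Chu-Tosatti-Weinkove~\cite{CTW}, applied on a resolution which is an isomorphism over the smooth locus of $\cM$. It says that $\rho-\beta_A$ is bounded, and is $C^{1,1}$ near every smooth point of $\cM$ over the disc, including the smooth points on $M_0$.

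Put $\Psi=\Phi_{2\pi}$ and $P_\tau=\iota_\tau\circ u_\tau:M\to\PP^N$. We will show $\Psi={\rm id}$. The idea is that $\Psi$ moves points by $O(1/t)$ in $\PP^N$, while $g_t$ shrinks lengths by a factor of at most $\sqrt t$.

Along the leaf through $x$, the metric $(he^{-\rho})^k$ is flat, so there is a holomorphic unit frame $e(\tau)$. The holomorphic functions
\[
w_i(\tau)=e^{\lambda_i\tau}s_i(u_\tau(x))/e(\tau)
\]
are homogeneous coordinates for $P_\tau(x)$. The norm $|w|^2=e^{k(\beta_A-\rho)}$ is bounded above and below. Cauchy's estimate on the half plane gives $|w'(\tau)|\le C/t$. The weights are integers, so $P_{t+2\pi i}(x)=P_t(\Psi x)$. Therefore
\begin{equation}\label{move}
\operatorname{dist}_{\PP^N}(P_t(x),P_t(\Psi x))\le C/t\qquad(x\in M).
\end{equation}

We need points for which $P_t(x)$ stays away from the singular set of $M_0$. Let $q\le0$ be an $\omega_{\FS}$-psh function on $\PP^N$, with analytic singularities exactly along that set, and let $q_R=\max(q,-R)$. View $\omega_t=\omega_{\rho(t)}$ and $\eta=\omega_{\beta_A(t)}$ on $M(t)$. Integration by parts gives
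\[
\int_{M(t)}(-q_R)\,\omega_t^n\le\int_{M(t)}(-q_R)\,\eta^n+C\sup|\rho-\beta_A|,
\]
with $C$ independent of $R$. As $t\to\infty$, the integral on the right converges to the corresponding integral over $M_0$. This is at most $\int_{M_0}(-q)\eta^n$, which is finite because $M_0$ is reduced. Since $P_t^*\omega_t=\omega$,
\[
\limsup_{t\to\infty}\int_{\{q\circ P_t<-R\}}\omega^n\le C/R .
\]

Let $U\subset M$ be open and nonempty. We can now fix $R$ so that, for all large $t$, some $x_t\in U$ has $q(P_t(x_t))\ge-R$. These points accumulate only on a compact subset of $M_0^{\rm reg}$. Near it, $\cM\to\C$ is a submersion and $\omega_t\le C\eta$. By (\ref{move}), the $g_t$-distance from $x_t$ to $\Psi x_t$ is at most $C/t$. By Lemma~\ref{harnack}, their $g_1$-distance is at most $C/\sqrt t$. So $\Psi$ has a fixed point in the closure of $U$. As $U$ is arbitrary, $\Psi={\rm id}$.

It remains to prove the last assertion of Theorem~\ref{periodic}. Let $\cM$ be normal with reduced central fiber, and suppose it induces a smooth regular ray. We have just shown $\Phi_{2\pi}={\rm id}$, with no base change. Section~\ref{fill} then gives a simple test configuration $\cM'$ whose algebraic ray differs from that of $\cM$ by $ct+O(1)$. On a common resolution, the two polarizations, divided by their exponents, therefore differ by a multiple of the central fiber. So the maps to $\cM$ and $\cM'$ contract the same curves. Both spaces are normal, hence $\cM\cong\cM'$, and $M_0$ is smooth. \qed

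\section{Toric examples}
Let $M=\PP^1$, with moment interval $[0,1]$ and $v_0=x\log x+(1-x)\log(1-x)$. We use the polytope representation, as in \cite{CT}. A symplectic potential $v$ gives, up to constant factors, the metric $v''dx^2+(v'')^{-1}dy^2$ with $y$ periodic, and the curvature $-(1/v'')''$. The distance $d_1$ is the $L^1$ distance of symplectic potentials. For a convex continuous function $f$, the path $v_0+tf$ is a geodesic ray.

The filtration of Theorem~\ref{criterion} is spanned by monomials, with weights $-\frac k2f(i/k)$. Its algebraic ray corresponds to the linear interpolation of $f$ at the points $i/k$. So the ray is induced by an $\R$-test configuration exactly when $f$ is piecewise linear with rational break points. In the first two examples, $f=|x-x_0|$ with $x_0\in(0,1)$ irrational, and the ray is not algebraic.

\medskip\noindent{\bf Example 1.} Let $\delta=\pi/2t$, $r=(x-x_0)^2+\delta^2$ and
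\[
v=v_0+\frac{x-x_0}\delta\arctan\frac{x-x_0}\delta-\frac12\log r .
\]
Then $v=v_0+tf+O(\log t)$, so these metrics shadow the ray. We have $v''=v_0''+1/r$, hence
\[
\frac1{v''}=\frac{x(1-x)\,r}{x(1-x)+r}.
\]
The denominator is bounded below, so the curvature is uniformly bounded. The diameter is $O(\log t)$. Thus the diameter bound in Theorem~\ref{main} cannot be dropped, even with bounded curvature.

\medskip\noindent{\bf Example 2.} Smooth $f$ to a convex function $f_t$ which agrees with $f$ outside an interval of length $1/t$. The potentials $v_0+tf_t$ shadow the ray. By the Cauchy-Schwarz inequality, $\int\sqrt{tf_t''}\,dx\le\sqrt2$, so the diameter is bounded. Thus the Ricci lower bound cannot be dropped.

\medskip\noindent{\bf Example 3.} For $f=x^2$ the ray is smooth regular and not algebraic. The hamiltonian flow rotates the circle over $x$ with speed proportional to $f'(x)$. So every leaf is periodic, but there is no common period. This is why a common period is required in Theorem~\ref{periodic}.

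\end{document}
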